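\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{Alternating rough shear flows always mix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study passive scalars on the torus stirred alternately by a horizontal and a vertical shear flow with fixed $C^\alpha$ profiles, $0<\alpha<1$. For Weierstrass profiles, and for almost every pair of profiles, we prove exponential mixing uniformly in the diffusivity $\nu$. This holds for all phases and all amplitudes bounded above and below, and in particular for time-periodic flows of any amplitude. The dissipation time is $(2+o(1))\log\log(1/\nu)/\log(1/\alpha)$, with a cutoff. When the switching times accumulate, the same two shears dissipate a fraction of the energy that is independent of the datum and of $\nu$, and we identify the threshold for this. Finally, sharp H\"older regularity alone forces a polylogarithmic dissipation time.
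\end{abstract}

\maketitle

\section{Introduction}
We consider the equation
\begin{equation}\label{eq:main}
\partial_t f+U\cdot\nabla f=\nu\Delta f,\qquad f(0)=f^{in},\qquad \int_{\T^2}f^{in}=0,
\end{equation}
on $\T^2$, where $\T=\R/2\pi\Z$. The passive scalar $f$ has diffusivity $\nu\in[0,1]$, and the velocity $U$ alternates between two shears. Fix profiles $u,v:\T\to\R$ and a bounded function $\chi\geq0$ on $[0,1]$ with integral one. Time is divided into steps $[t_j,t_{j+1})$ of length $\tau_j\leq1$, and during step $j$
\begin{equation}\label{eq:U}
U=\frac{a_j}{\tau_j}\,\chi\Big(\frac{t-t_j}{\tau_j}\Big)\times
\begin{cases}
(u(y-\omega_j),0),& j\text{ even},\\
(0,v(x-\omega_j)),& j\text{ odd}.
\end{cases}
\end{equation}
We call the choice of times $t_j$, amplitudes $a_j$ and phases $\omega_j$ a \emph{protocol}. It is \emph{regular} if $t_j=j$ and $0<a_-\leq|a_j|\leq a_+$ for all $j\geq 0$. Constant amplitudes and phases give a time-periodic flow. We write $S_\nu(t)$ for the solution operator of \eqref{eq:main} on mean-free $L^2$ functions.

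Colombo, Coti Zelati and Widmayer \cite{CCW} showed that roughness of a single shear can speed up dissipation, and pointed to the lack of a general theory relating regularity to mixing. A single shear, however, does not act on functions that are constant along its streamlines. We show that two rough shears mix all data, whichever regular protocol is used, and that the H\"older exponent determines the dissipation time to leading order. Roughness is measured as follows.

\begin{definition}\label{def:rough}
Let $\alpha\in(0,1)$. A function $u\in C^\alpha(\T)$ is \emph{$\alpha$-rough} if for every $\sigma\in(1,1/\alpha)$ there are $\sigma'<1/\alpha$ and $C,\rho>0$ such that
\begin{equation}\label{eq:rough}
\Big|\fint_I \e^{i\xi\,(u*\mu)(y)}\dd y\Big|\leq C\xi^{-\rho}
\end{equation}
for all $\xi\geq1$, all intervals $I$ of length $\xi^{-\sigma}$, and all probability measures $\mu$ supported in $[-\xi^{-\sigma'},\xi^{-\sigma'}]$.
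\end{definition}

Since $u\in C^\alpha$, the function $\e^{i\xi u}$ is nearly constant below the scale $\xi^{-1/\alpha}$. Condition \eqref{eq:rough} asks that it oscillate just above this scale, also after a fine averaging of $u$. We prove in Proposition \ref{prop:examples} that almost every function in $C^\alpha(\T)$ is $\alpha$-rough, and so is the Weierstrass function
\[
W(y)=\sum_{n\geq0}b^{-\alpha n}\cos(b^ny)
\]
for every integer $b\geq2$. For $0<\nu\leq1/3$ set
\[
L_\nu=\frac{\log\log(1/\nu)}{\log(1/\alpha)}.
\]

\begin{theorem}\label{thm:main}
Let $u,v$ be $\alpha$-rough. The following statements hold uniformly over all regular protocols with given $a_\pm$.
\begin{enumerate}
\item Exponential mixing: there are $C,c>0$ such that for all $\nu\in[0,1]$ and $t\geq0$,
\begin{equation}\label{eq:mixing}
\|f(t)\|_{H^{-1}}\leq C\e^{-ct}\|f^{in}\|_{H^1}.
\end{equation}
\item Doubly logarithmic dissipation time: for every $\eps\in(0,1)$,
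\begin{enumerate}
\item there are $C_\eps,c_\eps>0$ such that for all $\nu\in(0,1/3]$ and $t\geq0$,
\[
\|S_\nu(t)\|_{L^2\to L^2}\leq C_\eps\,\e^{-c_\eps(t-(2+\eps)L_\nu)};
\]
\item $\|S_\nu((2-\eps)L_\nu)\|_{L^2\to L^2}\to1$ as $\nu\to0$;
\item every fixed $f^{in}\in L^2$ is dissipated in half that time: as $\nu\to0$,
\[
\|f((1-\eps)L_\nu)\|_{L^2}\to\|f^{in}\|_{L^2},\qquad \|f((1+\eps)L_\nu)\|_{L^2}\to0 .
\]
\end{enumerate}
\end{enumerate}
\end{theorem}

So few steps are needed that they can be fitted into a bounded time interval, with very small amplitudes. This gives anomalous dissipation.

\begin{theorem}\label{thm:anomalous}
Let $u,v$ be $\alpha$-rough. Consider a protocol indexed by $j\in\Z$ whose steps fill the time interval $(0,1)$, with $\sup_j|a_j|/\tau_j<\infty$.
\begin{enumerate}
\item Suppose $|a_j|\geq\exp(-K\theta^{|j|})$ for all $j$, for some $K>0$ and $1\leq\theta<1/\alpha$. Then there is $c>0$ such that
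\[
\|S_\nu(1)\|_{L^2\to L^2}\leq1-c\qquad\text{for all }\nu\in(0,1].
\]
\item Suppose $|a_j|\leq\exp(-\theta^{j})$ for all large $j$, for some $\theta>1/\alpha$. Then $\|f(1)\|_{L^2}\to\|f^{in}\|_{L^2}$ as $\nu\to0$, for every $f^{in}\in L^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $\tau_j=2^{-|j|}/3$, $a_j=\e^{-j^2}$, $\omega_j=0$ and $\chi\in C_c^\infty(0,1)$, and repeat the protocol periodically. We obtain smooth periodic functions $g_1,g_2$ such that the flow
\[
U=\big(g_1(t)W(y),\,g_2(t)W(x)\big)
\]
satisfies $\|f(t)\|_{L^2}\leq C\e^{-ct}\|f^{in}\|_{L^2}$ with $C,c>0$ independent of $\nu\in(0,1]$. The same $g_1,g_2$ work for every $\alpha\in(0,1)$ and for almost every pair of $C^\alpha$ profiles.
\end{remark}

Our last result assumes nothing but regularity. We call $u\in C^\alpha(\T)$ \emph{sharply $\alpha$-H\"older} if $\sup_Iu-\inf_Iu\geq c|I|^\alpha$ for some $c>0$ and all intervals with $|I|\leq1$. The profiles of \cite{CCW} have this property, by Lemma 2.1 there.

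\begin{theorem}\label{thm:holder}
Let $u,v$ be sharply $\alpha$-H\"older, $0<\alpha<1$. There is $C>0$ such that for every regular protocol with given $a_\pm$, all $\nu\in(0,1/3]$ and $t\geq0$,
\[
\|S_\nu(t)\|_{L^2\to L^2}\leq2\exp\big(-|\log\nu|^{-C}\,t\big).
\]
\end{theorem}

This fails at $\alpha=1$. For tent profiles with $u(y)=-y$ and $v(x)=x$ near the origin, zero phases and a small constant amplitude, the period map is an elliptic linear map near the origin. It has smooth nonconstant invariant functions, so dissipation is not enhanced.

\subsection{Context of the results}
For one steady rough shear, the dissipation rate $\nu^{\alpha/(\alpha+2)}$ was obtained in \cite{Wei} for Weierstrass-type profiles and in \cite{CCW} for a self-affine family. Galeati and Gubinelli \cite{GG} found the generic mixing and dissipation exponents, using the $\rho$-irregularity of Catellier and Gubinelli \cite{CG}. Definition \ref{def:rough} is a variant of that notion, adapted to diffusion.

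With sine profiles, \eqref{eq:U} is Pierrehumbert's model \cite{P}. It mixes exponentially when the phases are independent and uniformly distributed \cite{BCG}, and does so uniformly in $\nu$ \cite{CIS}. Deterministic exponential mixing is known for piecewise linear profiles with suitable amplitudes \cite{MSW,ELM}. The dissipation time in \cite{ELM} is of order $|\log\nu|$, which is optimal for Lipschitz flows. To our knowledge, Theorem \ref{thm:main} is the first mixing result for this model that needs neither randomness nor a special or large amplitude, and the first to exhibit a doubly logarithmic dissipation time.

The theorem also widens the gap between mixing and dissipation found in \cite{CCW}. The exponential rate in \eqref{eq:mixing} cannot be improved in general (Remark \ref{rem:sharp}). The heuristic discussed in \cite{CCW} would convert it into a dissipation time of order $|\log\nu|$, whereas the true time is of order $\log|\log\nu|$.

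Anomalous dissipation is known for several constructed flows. These include alternating sawtooth shears whose frequency is tuned at each step \cite{DEIJ,EL,LLT} and the multiscale flow of \cite{AV}. Hess-Childs and Rowan \cite{HR} built a $C^\alpha$ flow for which $\|S_\nu(1)\|_{L^2\to L^2}\to0$, a stronger conclusion than ours. What is new in Theorem \ref{thm:anomalous} is that two fixed, generic shears suffice, together with the threshold $\theta=1/\alpha$.

\subsection*{Perspectives}
The proofs use $\alpha<1$ in an essential way. They do not address whether a smooth time-periodic flow on $\T^2$ can mix all data exponentially. We also do not know whether sharp H\"older regularity alone implies a doubly logarithmic dissipation time.

\subsection{About the proof}
A shear conserves the frequency $k$ along the flow. If it is $\alpha$-rough, it sends transversal frequencies $|n|\ll|k|^{1/\alpha}$ to frequencies $|n|\gtrsim|k|^{1/\alpha-}$, up to an error that is a negative power of $|k|$ in operator norm (Proposition \ref{prop:single}). The next shear conserves $n$ and acts on $k$ in the same way. Energy therefore climbs a ladder $N\to N^{1/\alpha}\to N^{1/\alpha^2}\to\cdots$ and almost never turns back, as in the ping-pong lemma of group theory. It reaches the dissipative frequencies in about $L_\nu$ steps. A worst-case datum first descends the ladder, which explains the factor $2$.

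We make this precise with a weighted norm that decreases at every step (Proposition \ref{prop:step}). The weight is modelled on the anisotropic Sobolev spaces used for Anosov maps \cite{BT,FRS}, although our maps are not differentiable. The idea that frequencies must grow either forward or backward in time appears, for Lipschitz maps, in the forwards-backwards principle of \cite{EL}.

\subsection{Notation}
We write $\|\cdot\|$ for the $L^2$ norm with respect to normalized measure, and for the corresponding operator norm. On $L^2(\T)$, $P_M$ is the projection onto frequencies $|n|\leq M$, and $P_{>M}=1-P_M$. Constants $c,C>0$ may change from line to line. They never depend on $\nu$ or on the phases. A quantity depending on a large parameter $\xi$ is \emph{negligible} if it is at most $C|\xi|^{-\rho}$ for some $C,\rho>0$.

\section{Examples of rough profiles}
A Borel set $\mathcal A\subset C^\alpha(\T)$ is prevalent \cite{HSY} if there is a random function $w$, whose law has compact support in $C^\alpha(\T)$, such that $\phi+w\in\mathcal A$ almost surely for every $\phi\in C^\alpha(\T)$. This is the meaning of ``almost every'' above.

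\begin{proposition}\label{prop:examples}
Let $\alpha\in(0,1)$.
\begin{enumerate}
\item The Weierstrass function $W$ is $\alpha$-rough for every integer $b\geq2$.
\item The $\alpha$-rough functions are prevalent in $C^\alpha(\T)$.
\end{enumerate}
\end{proposition}

In both proofs we fix $\sigma<\sigma_1<\sigma_2<1/\alpha$ and choose $\sigma'$ with
\[
1+(1-\alpha)\sigma_2<\sigma'<1/\alpha.
\]
We may assume that $\xi$ is large. For $\mu$ as in Definition \ref{def:rough},
\begin{equation}\label{eq:lip}
\operatorname{Lip}(w)\leq C\xi^{(1-\alpha)\sigma_2}\quad\Longrightarrow\quad \xi\|w*\mu-w\|_{L^\infty}\text{ is negligible.}
\end{equation}

The first part uses a transversality argument of the kind familiar for suspensions of expanding maps \cite{T}. Occupation measures of Weierstrass functions, which correspond to $\mu=\delta_0$, have recently been studied in dimension theory \cite{X1,X2}.

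\begin{proof}[Proof of Part (1)]
It is classical that $W\in C^\alpha$. Choose integers $p<m$ with $b^p\simeq\xi^{\sigma_1}$ and $b^m\simeq\xi^{\sigma_2}$, and put $\ell=m-p$. Let $w$ be the sum of the terms of $W$ with $n<m$. By \eqref{eq:lip}, up to a negligible error $\e^{i\xi W*\mu}=\e^{i\xi w}F$, where $|F|=1$ and $F$ has period $2\pi b^{-m}$.

Up to a negligible proportion, $I$ is a union of intervals $Q=2\pi b^{-p}[q,q+1]$ with $q\in\Z$. On $Q$ write $y=b^{-m}(z+2\pi j)$, where $z\in[0,2\pi)$ and $j$ ranges over $b^\ell$ consecutive integers. Then $\xi w(y)=\Lambda\phi_j(z)$, with
\[
\Lambda=\xi b^{-\alpha m}\simeq\xi^{1-\alpha\sigma_2},\qquad \phi_j(z)=\sum_{n=1}^m b^{\alpha n}\cos z_n,\qquad z_n=b^{-n}(z+2\pi j).
\]
Since $F(y)$ does not depend on $j$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big|\fint_Q\e^{i\xi w}F\dd y\Big|^2\leq b^{-2\ell}\sum_{j,j'}\fint_0^{2\pi}\e^{i\Lambda(\phi_j-\phi_{j'})}\dd z .
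\end{equation}
With $r=b^{\alpha-1}<1$ we have $\phi_j'=-\sum_{n=1}^m r^n\sin z_n$ and $|\phi_j''|\leq C$. If $j$ is chosen uniformly, then $(z_1,\dots,z_\ell)$ is a uniformly chosen backward orbit of $z$ under multiplication by $b$ on $\T$. We claim that there are $C,\kappa>0$ such that
\begin{equation}\label{eq:smallball}
\mathbb P\big(|\phi_j'(z)-s|\leq\eps\big)\leq C\eps^\kappa\qquad\text{for all }z,\ s\in\R,\ \eps\geq r^\ell .
\end{equation}

Let $\Sigma(z)$ be the set of sums $\sum_{n\geq1}r^n\sin z_n$ over all infinite backward orbits of $z$. Its diameter is continuous on $\T$. If the diameter vanishes at a point, it vanishes at all preimages of that point, hence everywhere. In that case $\Sigma(z)=\{h(z)\}$ with $h$ continuous and $h(bz)=r\sin z+rh(z)$. Comparing Fourier coefficients gives $\widehat h(1)\neq0$ and $\widehat h(b^n)=r^{-n}\widehat h(1)$, which is impossible. So $\operatorname{diam}\Sigma(z)>4d$ for some $d>0$ and all $z$.

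Choose $n_0$ with $\sum_{n>n_0}r^n\leq d/2$. Every $z$ then has two backward orbits of length $n_0$ whose continuations, finite or infinite, give sums at distance at least $2d$. An interval of length less than $2d$ misses all continuations of one of the two. Apply this at the point $z_n$, rescaling by $r^{-n}$. Given $z_1,\dots,z_n$, the next $n_0$ choices rule out the event in \eqref{eq:smallball} with probability at least $b^{-n_0}$, provided $n+n_0\leq\ell$ and $\eps r^{-n}<d$. There are at least $c\log(1/\eps)-C$ such consecutive blocks, and \eqref{eq:smallball} follows.

Now split $[0,2\pi]$ into intervals of length about $c\eps$. On each of them, \eqref{eq:smallball} and the bound on $\phi_j''$ show that $|\phi_j'-\phi_{j'}'|\geq\eps/2$ throughout, for all but a proportion $C\eps^\kappa$ of the pairs. For the pairs satisfying this bound, integration by parts bounds the integral over the interval by $C/(\Lambda\eps)$. Thus \eqref{eq:CS} is at most $C\eps^\kappa+C/(\Lambda\eps^2)$. This is negligible for $\eps=\max(r^\ell,\Lambda^{-1/3})$.
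\end{proof}

\begin{proof}[Proof of Part (2)]
By subdividing $I$, we see that \eqref{eq:rough} for one $\sigma$ implies it for all smaller ones, so it suffices to consider rational $\sigma$. For fixed $\sigma,\sigma',C,\rho$ the condition is closed. Hence the $\alpha$-rough functions form a Borel set.

Let $\psi(z)=\max(0,\min(z,1-z))$, and let $X_{m,j}$ be independent and uniform on $[-1,1]$. For $y\in[0,2\pi]$ set
\[
w_m(y)=\frac{2^{-\alpha m}}{m}\sum_{j=0}^{2^m-1}X_{m,j}\,\psi\Big(\frac{2^my}{2\pi}-j\Big).
\]
We have $|w_m(y)-w_m(y')|\leq Cm^{-1}2^{-\alpha m}\min(1,2^m|y-y'|)$. Thus $\sum_{m\geq m_0}w_m$ has $C^\alpha$ norm at most $C/m_0$, and the law of $\sum_{m\geq1} w_m$ has compact support. Fix $\phi\in C^\alpha$ and let $u=\phi+\sum_{m\geq1} w_m$.

Let $R$ be a power of $2$, let $\xi\in[R,2R]$, and choose $m$ with $2^m\simeq R^{\sigma_2}$. First fix $\xi,I,\mu$. By \eqref{eq:lip}, up to a negligible error $\e^{i\xi u*\mu}=\e^{i\xi w_m}F$, where $|F|=1$ and $F$ is independent of $w_m$. Up to a negligible proportion, $I$ consists of $n\simeq R^{\sigma_2-\sigma}$ dyadic cells of generation $m$. Given $F$, the averages of $\e^{i\xi w_m}F$ over these cells are independent and bounded by one. Their means are bounded by
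\[
\int_0^1\min\Big(1,\frac{m2^{\alpha m}}{\xi\psi(z)}\Big)\dd z,
\]
which is negligible. Apply Hoeffding's inequality with deviation $n^{-1/4}$. It shows that \eqref{eq:rough} holds, with deterministic $C,\rho$, outside an event of probability $4\exp(-cR^{(\sigma_2-\sigma)/2})$.

To treat all $\xi,I,\mu$ at once, take $0<\eps<\min(1,\sigma_2-\sigma)/4$ and increase $\sigma'$ so that $\sigma'\geq1/\alpha-\eps$. Move the mass of $\mu$ to the grid $R^{-1/\alpha-\eps}\Z$, and round the resulting $O(R^{2\eps})$ masses to multiples of $R^{-3}$, keeping total mass one. This changes $\xi\,u*\mu$ negligibly. For $\xi$ and $I$, a number of values polynomial in $R$ suffices. So only $\exp(CR^{2\eps}\log R)$ cases have to be considered, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Estimates for a single shear}
For $\xi\in\R$ and $\eta\in[0,1]$, let $G=G(\xi,\eta)$ be the solution operator on $L^2(\T)$, from time $0$ to time $1$, of
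\begin{equation}\label{eq:g}
\partial_sg+i\xi\chi(s)u(y)g=\eta\,\partial_y^2g .
\end{equation}
It is a contraction, and $G(\xi,0)=\e^{-i\xi u}$. The next proposition says that $g$ cannot have low frequency both before and after the shear.

\begin{proposition}\label{prop:single}
The following bounds hold uniformly in $\eta\in[0,1]$.
\begin{enumerate}
\item If $u$ is $\alpha$-rough and $\sigma<1/\alpha$, there are $C,\rho>0$ such that
\[
\|P_MGP_M\|\leq C|\xi|^{-\rho}\qquad\text{for }M=|\xi|^\sigma,\ |\xi|\geq1 .
\]
\item If $u$ is sharply $\alpha$-H\"older, there are $\kappa,c>0$ such that $\|P_MGP_M\|\leq1-c$ for $M=\kappa|\xi|^{1/\alpha}$ and all large $|\xi|$.
\item In either case, for all $M\geq0$ and $0<\xi_-\leq\xi_+$ there is $c>0$ such that $\|P_MGP_M\|\leq1-c$ whenever $\xi_-\leq|\xi|\leq\xi_+$.
\end{enumerate}
\end{proposition}

\subsection{Preliminaries}
Let $B$ be a Brownian motion with variance $2\eta s$, and let $\mu_B$ be the image of $\chi(s)\dd s$ under $s\mapsto-B_{1-s}$. The Feynman--Kac formula reads
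\begin{equation}\label{eq:FK}
Gg(y)=\E\big[\e^{-i\xi\,(u*\mu_B)(y)}g(y+B_1)\big].
\end{equation}
Let $F=\E\,\e^{-i\xi\,u*\mu_B}$. Since $\|g(\cdot+h)-g\|\leq M|h|\|g\|$ when $g=P_Mg$, and since $u\in C^\alpha$,
\begin{equation}\label{eq:close}
\|(G-F)P_M\|\leq CM\eta^{1/2},\qquad \|F-\e^{-i\xi u}\|_{L^\infty}\leq C|\xi|\eta^{\alpha/2}.
\end{equation}
The same bounds hold for the solution operator from $s_1$ to $s_2$, with $\xi$ replaced by $\xi\int_{s_1}^{s_2}\chi$ and $\eta$ by $\eta(s_2-s_1)$.

\begin{lemma}\label{lem:mult}
If $|F|\leq1$ and $h>0$, then $\|P_MFP_M\|\leq\sup_{|I|=h}\big|\fint_IF\big|+Mh$.
\end{lemma}

\begin{proof}
Let $g_1,g_2$ be unit vectors in the range of $P_M$, and put $H=g_1\overline{g_2}$. Then $\|H\|_{L^1}\leq1$ and $\|H'\|_{L^1}\leq2M$. Denote by a subscript $h$ the centered moving average over intervals of length $h$. We have $\fint FH=\fint F_hH+\fint F(H-H_h)$ and $\|H-H_h\|_{L^1}\leq Mh$.
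\end{proof}

When \eqref{eq:close} is not useful, we rely on enhanced dissipation instead. For $\sigma=1/\alpha$, the following lemma gives the rate of \cite{Wei,CCW}. We need it without a prefactor and with a time-dependent amplitude.

\begin{lemma}\label{lem:diss}
Let $u\in C^\alpha$, $0<\sigma\leq1/\alpha$, $0<\kappa\leq1$ and $q<1$. Suppose $\|P_M\e^{-i\xi u}P_M\|\leq q$ for $M=\kappa|\xi|^\sigma$ and all large $|\xi|$. For every small $\eps_0>0$ there is $c>0$ such that, if $|\xi|$ is large and $|\xi|\eta^{\alpha/2}\geq\eps_0$, then
\[
\|G\|\leq\exp\Big(-c\,|\xi|^{2\sigma-2/\alpha}\big(|\xi|\eta^{\alpha/2}\big)^{2/(2+\alpha)}\Big).
\]
\end{lemma}

\begin{proof}
Let $J$ be the least positive integer for which $\zeta=|\xi|/J$ satisfies $\zeta(2\eta/J)^{\alpha/2}\leq\eps_0$. Then
\[
J\simeq(|\xi|\eta^{\alpha/2})^{2/(2+\alpha)},\qquad \eta/J\simeq\zeta^{-2/\alpha},\qquad c|\xi|^{\alpha/(2+\alpha)}\leq\zeta\leq|\xi| .
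\]
Divide $[0,1]$ into $J$ intervals on each of which $\int\chi=1/J$. At least half of them have length at most $2/J$. On one of these, let $g$ solve \eqref{eq:g} with initial norm one, and let $D=2\eta\int\|\partial_yg\|^2\dd s$ be the energy it loses.

Split this interval into three parts with $\int\chi=1/(3J)$. Each has length at least $c/J$, because $\chi$ is bounded. So there are times $s_1$ in the first part and $s_2$ in the last at which $\|\partial_yg\|^2\leq CDJ/\eta$. Moreover $|\xi|\int_{s_1}^{s_2}\chi\in[\zeta/3,\zeta]$.

Take $M=\kappa(\zeta/3)^\sigma$, so that $M(2\eta/J)^{1/2}\leq\eps_0^{1/\alpha}$. By \eqref{eq:close}, the solution operator $G'$ from $s_1$ to $s_2$ satisfies $\|P_MG'P_M\|\leq q+C\eps_0\leq(1+q)/2$. Therefore
\[
\sqrt{1-D}\leq\|g(s_2)\|\leq\frac{1+q}2+\|P_{>M}g(s_1)\|+\|P_{>M}g(s_2)\|\leq\frac{1+q}{2}+\frac CM\sqrt{\frac{DJ}{\eta}} .
\]
It follows that $D\geq c\min(1,\eta M^2/J)\geq c|\xi|^{2\sigma-2/\alpha}$. We conclude by multiplying the resulting bounds over at least $J/2$ intervals.
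\end{proof}

\subsection{Proof of Proposition \ref{prop:single}}
\emph{Part (1).} We may assume that $\sigma>1$ and that $|\xi|$ is large. Pick $\sigma_1\in(\sigma,1/\alpha)$, let $\sigma'$ be given by Definition \ref{def:rough} for $\sigma_1$, and fix $\sigma''$ with $\max(\sigma,\sigma')<\sigma''<1/\alpha$.

Suppose $\eta^{1/2}\leq|\xi|^{-\sigma''}$. Outside an event of probability $C|\xi|^{\sigma'-\sigma''}$, the measure $\mu_B$ is supported in $[-|\xi|^{-\sigma'},|\xi|^{-\sigma'}]$. Hence the averages of $F$ over intervals of length $|\xi|^{-\sigma_1}$ are negligible. The claim follows from Lemma \ref{lem:mult} and the first bound in \eqref{eq:close}. In particular, it holds for $\eta=0$ and every $\sigma<1/\alpha$.

If instead $\eta^{1/2}>|\xi|^{-\sigma''}$, then $|\xi|\eta^{\alpha/2}\geq|\xi|^{1-\alpha\sigma''}$. Lemma \ref{lem:diss}, applied with an exponent close enough to $1/\alpha$, gives $\|G\|\leq\exp(-c|\xi|^c)$.

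\emph{Part (2).} Let $h=([u]_{C^\alpha}|\xi|)^{-1/\alpha}$. On an interval $I$ of length $h$, the oscillation of $\xi u$ lies between a positive constant and $1$. By H\"older continuity, $\xi u$ stays within a third of this oscillation from its maximum on a fixed proportion of $I$, and likewise for its minimum. Thus $|\fint_I\e^{-i\xi u}|\leq1-c$. For small $\kappa$, Lemma \ref{lem:mult} gives the claim at $\eta=0$. By \eqref{eq:close} it persists for $|\xi|\eta^{\alpha/2}\leq\eps_0$ with $\eps_0$ small. Lemma \ref{lem:diss} with $\sigma=1/\alpha$ covers the remaining range.

\emph{Part (3).} By \eqref{eq:FK} and Brownian scaling, the finite matrix $P_MGP_M$ is continuous in $(\xi,\eta)$. It therefore suffices to show that its norm is not $1$ for any $\xi\neq0$. Otherwise there are trigonometric polynomials $g$ and $Gg$, both of norm one. If $\eta>0$, no energy is lost, so the solution of \eqref{eq:g} is independent of $y$, which forces $u$ to be constant. If $\eta=0$, then $\e^{-i\xi u}=Gg/g$ is smooth on some interval, and so is $u$. Both conclusions contradict either hypothesis on $u$. \qed

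\section{Mixing properties}
Let $A_j$ be the solution operator of step $j$. During this step we label Fourier modes by $(k,n)$, where $k$ is the frequency along the flow and $n$ is the transversal frequency. The two labels are exchanged at the next step. The operator $A_j$ conserves $k$, and on the $k$-th mode it acts as
\begin{equation}\label{eq:step}
\e^{-\nu\tau_jk^2}\,G(a_jk,\nu\tau_j),
\end{equation}
conjugated by the translation by $\omega_j$. Translations commute with Fourier multipliers, so the phases play no role below.

For a small $\delta>0$ and a threshold $N\geq1$, define
\[
\lambda_N(k)=\max(1,|k|/N)^\delta,\qquad
w_N(k,n)=\begin{cases}\lambda_N(n),&|n|>|k|,\\ 1/\lambda_N(k),&|n|\leq|k|.\end{cases}
\]
The weight is large on modes that can descend the ladder and small on those that are about to climb it. In the labels of step $j$, set
\[
\|f\|_{j,N}^2=\sum_{k,n}w_N(k,n)^2|\widehat f(k,n)|^2 .
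\]

\begin{proposition}\label{prop:step}
Let $u,v$ be $\alpha$-rough and $1<\gamma<1/\alpha$. There are $\delta\in(0,\alpha)$, $\beta>0$ and $N_*$ such that the following hold for all $N\geq N_*$ and $\nu\in[0,1]$.
\begin{enumerate}
\item If $N',N''\in[N,N^\gamma]$ and $|a_j|\geq N^{-\beta}$, then $\|A_jf\|_{j+1,N''}\leq\|f\|_{j,N'}$.
\item If $N^{-\beta}\leq a_-\leq|a_j|,|a_{j+1}|\leq a_+$, there is $c=c(N,a_\pm)>0$ such that
\[
\|A_{j+1}A_jf\|_{j+2,N}\leq(1-c)\|f\|_{j,N}\qquad\text{for all mean-free }f .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\gamma<\sigma_1<\sigma<1/\alpha$ and put $\beta=1-\sigma_1/\sigma$. Let $\rho$ be given by Proposition \ref{prop:single}(1) for $\sigma$ and both profiles. Choose $\delta\in(0,\alpha)$ with $2\delta<\rho(1-\beta)$.

\emph{Part (1).} We treat each $k$ separately. In the labels of step $j$, the weight is $w_{N'}(k,n)$ before the step and $w_{N''}(n,k)$ after it. If $|k|\leq N$, the first is at least one and the second is at most one, so there is nothing to prove.

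Let $|k|>N$ and $M=|k|^{\sigma_1}$. Then $|a_jk|\geq|k|^{1-\beta}$ and $M\leq|a_jk|^\sigma$, so that
\[
\|P_MG(a_jk,\nu\tau_j)P_M\|\leq C|k|^{-\rho(1-\beta)} .
\]
Put $\Lambda_1=(|k|/N)^\delta\geq1$ and $\Lambda_2=(M/N^\gamma)^\delta$. By the definition of the weights,
\[
\max\Big(\frac1{w_{N'}(k,n)},\,w_{N''}(n,k)\Big)\leq
\begin{cases}\Lambda_1,&|n|\leq M,\\ 1/\Lambda_2,&|n|>M.\end{cases}
\]
Decompose $G$ into four blocks using $P_M$ and $P_{>M}$. Its norm between the weighted spaces is at most
\begin{equation}\label{eq:blocks}
C\Lambda_1^2|k|^{-\rho(1-\beta)}+2\frac{\Lambda_1}{\Lambda_2}+\frac1{\Lambda_2^2}.
\end{equation}
The first term is at most $CN^{2\delta-\rho(1-\beta)}$, and
\[
\frac1{\Lambda_2}\leq\frac{\Lambda_1}{\Lambda_2}=\big(|k|^{1-\sigma_1}N^{\gamma-1}\big)^\delta\leq N^{-\delta(\sigma_1-\gamma)} .
\]
Hence \eqref{eq:blocks} is at most $1/2$ if $N_*$ is large.

\emph{Part (2).} Now $N'=N''=N$. We first show that each step contracts the modes $k\neq0$ by a factor $1-c$. For $|k|>N$ this was just proved. For $0<|k|\leq N$ we must bound $TGT$, where $T$ is the Fourier multiplier $1/\lambda_N(n)$. Suppose $\|g\|=1$ and $\|TGTg\|\geq1-\eps$. Since $T\leq2^{-\delta}$ at frequencies above $2N$, both $\|P_{>2N}g\|$ and $\|P_{>2N}GTg\|$ are at most $C\sqrt\eps$. Thus
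\[
1-\eps\leq\|GTg\|\leq\|P_{2N}GP_{2N}\|+C\sqrt\eps ,
\]
and Proposition \ref{prop:single}(3) gives $\eps\geq c$.

Finally write $f=f'+f''$, where $f''$ consists of the modes with $k=0$. The functions $A_jf'$ and $A_jf''$ have disjoint Fourier supports. Since $f$ is mean-free, all modes of $A_jf''$ have $n\neq0$, and such modes are strictly contracted by step $j+1$. Therefore
\[
\|A_{j+1}A_jf\|_{j+2,N}^2\leq\|A_jf'\|_{j+1,N}^2+(1-c)\|A_jf''\|_{j+1,N}^2\leq(1-c)\|f\|_{j,N}^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}
Fix any $\gamma\in(1,1/\alpha)$, and $N\geq N_*$ with $N^{-\beta}\leq a_-$. The weight satisfies $w_N^{\pm1}\leq(1+k^2+n^2)^{\delta/2}$. Iterating Proposition \ref{prop:step}, we get at integer times
\[
\|f(j)\|_{H^{-\delta}}\leq\|f(j)\|_{j,N}\leq C\e^{-cj}\|f^{in}\|_{0,N}\leq C\e^{-cj}\|f^{in}\|_{H^\delta}.
\]
Let $t\in[j,j+1]$, with $j$ even, say. By the Feynman--Kac formula, the adjoint of the solution operator from $j$ to $t$ is an average of compositions with maps $\Phi(x,y)=(x+V(y),y+z)$, where $[V]_{C^\alpha}\leq C$. For such a map and $|h|\leq1$,
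\[
\|\varphi\circ\Phi(\cdot+h)-\varphi\circ\Phi\|\leq C|h|^\alpha\|\nabla\varphi\| .
\]
As $\delta<\alpha$, the adjoint is uniformly bounded from $H^1$ to $H^\delta$. So $\|f(t)\|_{H^{-1}}\leq C\|f(j)\|_{H^{-\delta}}$, which proves \eqref{eq:mixing}. \qed

\begin{remark}\label{rem:sharp}
No superexponential bound holds uniformly in the phases. Take $\nu=0$, $f^{in}=\e^{ix}$ and $a_j=a$ with $q=\fint\e^{-iau}\neq0$, as is the case for small $a$. If we average over independent uniform phases, the coefficient of $\e^{ix}$ in $f(2j)$ has mean $q^j$. So for each $j$ some choice of phases gives $\|f(2j)\|_{H^{-1}}\geq c|q|^j$.
\end{remark}

\begin{remark}
For $\nu=0$, the proof uses \eqref{eq:rough} only with $\mu=\delta_0$ and a single $\sigma>1$. This covers the profiles of \cite{CCW}. By construction, on each grid interval of length $\pi p^{-m/\alpha}$ such a profile is uniformly distributed over an interval of length $p^{-m}$. The average of $\e^{i\xi u}$ there is thus at most $2p^m/\xi$ in modulus.
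\end{remark}

\section{Enhanced dissipation}
The upper bounds in Theorems \ref{thm:main} and \ref{thm:anomalous} both come from raising the threshold $N$ before and after a central block of steps. At the two ends, the weight is then absorbed by diffusion.

\begin{proposition}\label{prop:ladder}
In the setting of Proposition \ref{prop:step}, let $N\geq N_*$ and let $m,\ell\geq1$ be integers. Put $N_j=N^{\gamma^{d(j)}}$, where $d(j)$ is the distance from $j$ to $[0,2m]$. Suppose that
\begin{enumerate}
\item[(i)] $N^{-\beta}\leq a_-\leq|a_j|\leq a_+$ for $0\leq j<2m$;
\item[(ii)] $|a_j|\geq\min(N_j,N_{j+1})^{-\beta}$ for $-\ell\leq j<2m+\ell$;
\item[(iii)] $\nu\tau_jN^{2\gamma^\ell}\geq1$ for $j=-\ell-1$ and $j=2m+\ell$.
\end{enumerate}
Then, with $c=c(N,a_\pm)>0$, every mean-free $f$ satisfies
\begin{align}
\|A_{-1}\cdots A_{-\ell-1}f\|_{0,N}&\leq\|f\|,\label{eq:in}\\
\|A_{2m+\ell}\cdots A_0f\|&\leq(1-c)^m\|f\|_{0,N}.\label{eq:out}
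\end{align}
\end{proposition}

\begin{proof}
Let $\bar N=N^{\gamma^\ell}$. In the two extreme steps, (iii) gives $\lambda_{\bar N}(k)\e^{-\nu\tau_jk^2}\leq1$ for all $k$. We have $w_{\bar N}(k,n)\leq\lambda_{\bar N}(n)$, and $n$ is the frequency conserved by the preceding step. By \eqref{eq:step}, it follows that $\|A_{-\ell-1}f\|_{-\ell,\bar N}\leq\|f\|$. Likewise $w_{\bar N}(k,n)\geq1/\lambda_{\bar N}(k)$ gives $\|A_{2m+\ell}f\|\leq\|f\|_{2m+\ell,\bar N}$. For the other steps we use the norms $\|\cdot\|_{j,N_j}$. We apply Proposition \ref{prop:step}(2) in the central block, and Proposition \ref{prop:step}(1) outside it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}
\emph{Upper bounds.} Choose $\gamma\in(1,1/\alpha)$ with $\log(1/\alpha)\leq(1+\eps/2)\log\gamma$. Fix $N\geq\max(N_*,\e)$ with $N^{-\beta}\leq a_-$, and let
\[
\ell=\Big\lceil\frac{\log\log(1/\nu)}{\log\gamma}\Big\rceil\leq(1+\eps/2)L_\nu+1 .
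\]
Then (i)--(iii) hold for a regular protocol and every $m$, after a shift of the index $j$. Combining \eqref{eq:in} and \eqref{eq:out} gives $\|S_\nu(2m+2\ell+2)\|\leq(1-c)^m$. Since the $L^2$ norm is nonincreasing, this proves (a).

For smooth $f^{in}$, \eqref{eq:out} alone gives $\|f(2m+\ell+1)\|\leq(1-c)^m\|f^{in}\|_{H^1}$. Taking $m$ of order $\eps L_\nu$ proves the second limit in (c). It extends to all of $L^2$ by density.

\emph{Lower bounds.} Here we only use $u,v\in C^\alpha$ and $|a_j|\leq a_+$. Let $f_j$ be the values at integer times of an inviscid solution, so that $f_{j+1}=f_j\circ\Phi_j$ for a shear map $\Phi_j$. Suppose that $f_{j_0}$ is a fixed smooth function. The maps $\Phi_j^{\pm1}$ are $\alpha$-H\"older with a common constant $K\geq1$. A composition of $n$ of them is therefore $\alpha^n$-H\"older with constant $K^{1/(1-\alpha)}$. Hence $f_j$ is $\alpha^{|j-j_0|}$-H\"older, with a constant independent of $j$ and $j_0$.

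By the Feynman--Kac formula, $A_jf_j(z)=\E f_j(Z)$ for a random point $Z$ with $\E|Z-\Phi_j(z)|\leq C\nu^{\alpha/2}$. Jensen's inequality gives, for $|j-j_0|\leq(1-\eps/2)L_\nu+2$,
\[
\|A_jf_j-f_{j+1}\|_{L^\infty}\leq C\nu^{\alpha^{|j-j_0|+1}/2}\leq C\exp\big(-c\,|\log\nu|^{\eps/2}\big).
\]
The sum of $O(L_\nu)$ such errors tends to zero, and each $A_j$ is a contraction. So the viscous solution with datum $f_0$ stays close to $f_j$ as long as all indices are in this range. Moreover, $\|f_j\|$ is constant.

Taking $j_0=0$ and using density gives the first limit in (c). Taking $j_0=\lceil(1-\eps/2)L_\nu\rceil$ and $f_{j_0}=\cos x$, and stopping at time $2j_0$, gives (b). \qed

\subsection{Proof of Theorem \ref{thm:anomalous}}
\emph{Part (1).} Choose $\gamma\in(\theta,1/\alpha)$ and $m=1$. Let $a_-$ and $a_+$ be the smaller and the larger of $|a_0|,|a_1|$. We have $\min(N_j,N_{j+1})\geq N^{\gamma^{|j|-2}}$. Hence (i) and (ii) hold for every $\ell$ once $N\geq N_*$ satisfies $\beta\log N\geq K\gamma^2$. This choice does not depend on $\nu$. Since $\tau_j\geq c|a_j|\geq c\exp(-K\theta^{|j|})$, for each $\nu>0$ condition (iii) holds when $\ell$ is large. By Proposition \ref{prop:ladder}, the steps from $-\ell-1$ to $\ell+2$ contract the $L^2$ norm by $1-c$. The rest of the evolution does not increase it.

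\emph{Part (2).} By density we may take $f^{in}=\varphi$ smooth. For fixed $\nu>0$, the function $\varphi_J=A_{J-1}\cdots A_{-J}\varphi$ converges to $f(1)$ in $L^2$ as $J\to\infty$. We use the fluctuation-dissipation identity \cite{DE}. Let $Z,Z'$ be the endpoints, at time $t_{-J}$, of two independent backward stochastic trajectories started from $z$ at time $t_J$. Since $\varphi_J(z)=\E\varphi(Z)$ and Lebesgue measure is preserved,
\begin{equation}\label{eq:FDR}
\|\varphi\|^2-\|\varphi_J\|^2=\frac12\fint_{\T^2}\E|\varphi(Z)-\varphi(Z')|^2\dd z .
\end{equation}

Let $\varrho$ be the largest distance between the two driving noises. It tends to zero in probability as $\nu\to0$, uniformly in $J$. Let $Y(t)$ be the difference of the trajectories minus the difference of the noises, and put $r_j=\varrho+|Y(t_j)|$. Then $r_J=\varrho$ and $|Z-Z'|\leq r_{-J}$. During each step the transversal component of $Y$ is constant, so
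\begin{equation}\label{eq:rec}
r_j\leq r_{j+1}+C|a_j|\min(1,r_{j+1}^\alpha).
\end{equation}
It suffices to show that $r_{-J}\to0$ as $\varrho\to0$, uniformly for large $J$.

Fix $j_0\geq0$ such that $C|a_j|\leq1/2$ for $j\geq j_0$. For a large $\Lambda$, the sequence $R_j=\exp(-\Lambda\alpha^{-j})$ satisfies $R_{j+1}^\alpha=R_j$ and $R_{j+1}\leq R_j/2$ for $j\geq j_0$. Thus $r_{j+1}\leq R_{j+1}$ implies $r_j\leq R_j$ for these $j$. Because $\theta>1/\alpha$, there is $j_1\geq j_0$ with $C\sum_{j\geq j_1}|a_j|\leq R_{j_1}/2$. If $\varrho\leq R_{j_1}/2$, then \eqref{eq:rec} gives $r_{\min(J,j_1)}\leq R_{j_1}$, and hence $r_{j_0}\leq R_{j_0}$.

As $\Lambda$ is arbitrary, $r_{j_0}\to0$ when $\varrho\to0$. By \eqref{eq:rec}, so does $r_{-n}$ for each fixed $n\geq0$. Finally $r_{-J}\leq r_{-n}+C\sum_{j<-n}|a_j|$, and $\sum_j|a_j|\leq C\sum_j\tau_j<\infty$. Thus \eqref{eq:FDR} tends to zero as $\nu\to0$, uniformly for large $J$. \qed

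\subsection{Proof of Theorem \ref{thm:holder}}
Fix $\sigma\in(1,1/\alpha)$. By Parts (2) and (3) of Proposition \ref{prop:single}, there is $c>0$ such that
\[
\|P_MG(a_jk,\nu)P_M\|\leq1-c,\qquad M=2|k|^\sigma,
\]
for all $j$ and all $k\neq0$. Let $g$ and $g'$ be the $k$-th modes of the solution before and after step $j$. Then $\|g'\|\leq(1-c)\|g\|+\|P_{>M}g\|+\|P_{>M}g'\|$, and consequently
\begin{equation}\label{eq:obs}
\|g\|^2\leq C\big(\|g\|^2-\|g'\|^2+\|P_{>M}g\|^2+\|P_{>M}g'\|^2\big).
\end{equation}

Let $E_j(N)$ be the energy of $f(j)$ in the modes with $|k|\geq N$, in the labels of step $j$. Let $\ell\leq C(1+L_\nu)$ be the number of iterations of $N\mapsto2N^\sigma$ needed to pass from $1$ to a value at least $\nu^{-1/2}$. Let $D$ be the energy lost during steps $0,\dots,2\ell+1$.

We sum \eqref{eq:obs} over $|k|\geq N$. The transversal frequency of step $j$ is conserved by steps $j\pm1$, and these steps do not increase the energy at any of its values. Therefore
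\[
E_j(N)\leq C\big(D+E_{j-1}(2N^\sigma)+E_{j+1}(2N^\sigma)\big),\qquad 1\leq j\leq2\ell .
\]
If $\nu N^2\geq1$, then \eqref{eq:step} gives $E_j(N)\leq CD$ for $0\leq j\leq2\ell+1$. Iterating $\ell$ times, we find $E_\ell(1)+E_{\ell+1}(1)\leq C^\ell D$. Since $f$ is mean-free,
\[
\|f^{in}\|^2-D\leq\|f(\ell+1)\|^2\leq E_\ell(1)+E_{\ell+1}(1)\leq C^\ell D .
\]
So a fraction at least $|\log\nu|^{-C}$ of the energy is lost in $2\ell+2$ steps. The same argument applies from any integer time. Iterating it, and increasing $C$, proves the theorem. \qed

\end{document}
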